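\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Theorem}{Theorem}

\def\aa{{\boldsymbol a}}
\def\zz{{\boldsymbol z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathsf{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hd}{\hbar^{!}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Conf}{Conf}
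\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\res}{res}

\title{3d mirror symmetry of the flag variety\\ as a Fourier--Mukai transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The normalized vertex function of the cotangent bundle of the full flag variety is a generating series of Euler characteristics. By 3d mirror symmetry, it is symmetric in the K\"ahler and equivariant parameters. We prove that this symmetry holds for the individual cohomology groups. We compute these groups from the homology of the stack of chains of ample vector bundles on an elliptic curve. The degree of a quasimap becomes the rank of a chain, the torus weight becomes its degree, and mirror symmetry is induced by the Fourier--Mukai transform.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be the cotangent bundle of the variety of full flags in $\C^n$. Its 3d mirror $X^{!}$ is a second copy of $X$. The vertex function $V(\aa,\zz)$ of \cite{Ok} collects the equivariant Euler characteristics of the spaces of quasimaps from $\PP^1$ to $X$. It depends on the equivariant parameters $\aa$, the K\"ahler parameters $\zz$, the weight $\hbar$ of the symplectic form, and the weight $q$ rotating $\PP^1$. Put $\hd=q/\hbar$ and expand
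$$
\psi=\frac{V(\aa,\zz)}{V(0,\zz)}=\sum_{d,e\in\Z_{\ge0}^{n-1}}\psi_{d,e}(q,\hbar)\,\zz^d\aa^e .
$$
In this normalization, 3d mirror symmetry reads
\begin{equation}\label{num}
\psi_{d,e}(q,\hbar)=\psi_{e,d}(q,\hd).
\end{equation}
As an identity for Macdonald functions, (\ref{num}) is a theorem of Noumi and Shiraishi \cite{NS}. Dinkins \cite{Di} proved the full form of the duality predicted in \cite{AO}, which involves all fixed points and the elliptic stable envelopes. Dinkins and Smirnov \cite{DS} obtained their formula for the Euler characteristic of $K$-theoretic stable envelopes as a limit of that duality. Botta and Dinkins \cite{BD} proved mirror symmetry for finite type $A$ bow varieties by reduction to the full flag variety.

These results concern Euler characteristics, and they rest on difference equations. The two sides of (\ref{num}) come from moduli spaces of dimensions $2|d|$ and $2|e|$, where $|d|=\sum d_i$, and there is no evident map between these spaces. One would like to know whether (\ref{num}) comes from an isomorphism of cohomology groups, and which geometric operation exchanges a degree with a weight. We answer both questions.

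The groups in question are the following. Let $U^d$ be the space of based maps of degree $d$ from $\PP^1$ to the flag variety, and let $Z^d\supset U^d$ be the zastava space. Choose an equivariant resolution $\widetilde Z^d\to Z^d$, an isomorphism over $U^d$, in which the complement $D$ of $U^d$ is a simple normal crossing divisor. We set
\begin{equation}\label{groups}
H^{j,p}(d,e,m)=\text{the part of weight $\aa^eq^m$ in }H^j\big(\widetilde Z^d,\Omega^p(\log D)(-D)\big).
\end{equation}
These spaces are finite dimensional and independent of the resolution. Dividing by $V(0,\zz)$ removes exactly the singular quasimaps, so that (Proposition \ref{euler})
\begin{equation}\label{alt}
\psi_{d,e}=\sum_{j,p,m}(-1)^{j+p}q^m(\hd)^{|d|-p}\dim H^{j,p}(d,e,m).
\end{equation}
Our main result, Theorem \ref{mirror}, is an isomorphism
\begin{equation}\label{main}
H^{j,p}(d,e,m)\;\cong\;H^{\,j-|d|+|e|,\;|d|+|e|-p}\big(e,\,d,\,m+|d|-p\big)
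\end{equation}
for all $n$ and all values of the indices. Its alternating sum is (\ref{num}).

The isomorphism passes through an elliptic curve $E$. Let $\cM_{d,e}$ be the stack of chains $V_1\to\dots\to V_{n-1}$ of vector bundles on $E$, where $V_i$ has rank $d_i$, degree $e_i$, and positive Harder--Narasimhan slopes. Let $R_d$ be the ring of polynomials in the Chern classes of the fibers of the $V_i$ at a point. Theorem \ref{comparison} gives
$$
\bigoplus_{p,m}H^{j,p}(d,e,m)\cong\Ext^j_{R_d}\big(H^{BM}_*(\cM_{d,e}),R_d\big),
$$
where $p$ and $m$ are read from the Hodge decomposition on the right. The Fourier--Mukai transform exchanges rank and degree, and this yields (\ref{main}). The parameters $\hbar$ and $\hd$ count $H^{1,0}(E)$ and $H^{0,1}(E)$, so their exchange is Hodge symmetry.

Sections \ref{spaces} and \ref{vertex} recall the moduli spaces and the vertex function. In section \ref{forms} we study the groups (\ref{groups}), and in section \ref{chains} the stacks $\cM_{d,e}$. The two theorems are proved in section \ref{theorems}, by induction on $|d|$. Section \ref{example} checks a case with higher cohomology by hand.

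Several ideas used here have earlier sources. The space $U^d$ is the Coulomb branch of an unframed quiver \cite{BFN}. Our comparison is modeled on the genus one case of an expected relation between the Rozansky--Witten state spaces of a Coulomb branch and the cohomology of moduli of bundles with sections, see \cite{Na}. In physics, the self-duality of $X$ reflects the $S$-duality of four dimensional gauge theory \cite{GW}, whose predictions for the topology of monopole spaces were studied in \cite{SS}. Fourier--Mukai transforms of chains of length two appear in \cite{GHPT}, and the decomposition by slopes is familiar from the elliptic Hall algebra \cite{BS}. Mirror symmetry of graded vector spaces was tested for abelian theories in \cite{BuF} and for topological twists in \cite{BFK}. We know of no earlier lift of the mirror symmetry of vertex functions to cohomology for a nonabelian theory.

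Two limits of the result should be stated. We treat only the full flag variety of type $A$. Also, (\ref{num}) is an input to our argument, through a count of dimensions, so we do not obtain a new proof of it.

\section{Spaces of quasimaps}\label{spaces}

\subsection{Notations}
We work over $\C$. Degrees and weights are elements of $\Z^{n-1}$, with standard basis $\epsilon_i$. The positive roots are the vectors $\gamma=\epsilon_j+\dots+\epsilon_i$ with $j\le i$. We write
$$
\langle d,e\rangle=\sum_i d_ie_i-\sum_i d_ie_{i+1},\qquad (d,e)=\langle d,e\rangle+\langle e,d\rangle,\qquad d^*_i=d_{n-i}.
$$
Note that $\langle e^*,d^*\rangle=\langle d,e\rangle$.

\subsection{Zastava spaces}
Let $t$ be the coordinate on $\A^1\subset\PP^1$ and let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis of $\C^n$. A point of the variety $Z^d$ is a collection of vectors in $\bigwedge^i\C^n[t]$, $1\le i\le n-1$, satisfying the Pl\"ucker relations. The coefficient $P_i$ of $\mathbf e_1\wedge\dots\wedge\mathbf e_i$ must be monic of degree $d_i$, and the other coefficients must have smaller degree. We write $Q_i$ for the coefficient of $\mathbf e_1\wedge\dots\wedge\mathbf e_{i-1}\wedge\mathbf e_{i+1}$. The open set $U^d$ is the locus where none of the vectors has a zero.

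Let $\A^d=\mathrm{Spec}\,R_d$ be the space of collections $(P_i)$, and let $\omega_d$ be the module of forms of top degree on it. The roots of $P_i$ are denoted by $w_{i,r}$. By \emph{the diagonal} we mean the line in $\A^d$ on which all $w_{i,r}$ coincide.

The variety $Z^d$ is normal and affine of dimension $2|d|$, and all fibers of $Z^d\to\A^d$ have dimension $|d|$. The subset $U^d$ is smooth, and its complement is the zero set of a function. For these facts see \cite{BFGM,BF,BDF}.

The maximal torus $\bA\subset PGL_n$ and the torus $\C^\times_q$ act on $Z^d$. The coefficient of $t^k$ has weight $q^{d_i-k}$ in $P_i$ and weight $a_iq^{d_i-k}$ in $Q_i$. The ring $\C[Z^d]$ is generated over $R_d$ by functions whose $\bA$-weights are nonzero elements of $\Z_{\ge0}^{n-1}$. Passing to annihilators of flags identifies $(Z^d,U^d)$ with $(Z^{d^*},U^{d^*})$ and $a_i$ with $a_{n-i}$. Hence
\begin{equation}\label{flip}
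H^{j,p}(d,e,m)\cong H^{j,p}(d^*,e^*,m).
\end{equation}

We need two explicit cases. If $d=k\epsilon_i$, then $Z^d=\A^{2k}$ is the space of pairs $(P_i,Q_i)$, and $U^d$ consists of the coprime pairs. If $d=\epsilon_i+\epsilon_{i+1}$ and $\delta=w_{i+1,1}-w_{i,1}$, then
\begin{equation}\label{conifold}
Z^d=\{Q_iQ_{i+1}=\delta F\}\subset\A^5,\qquad U^d=\{F\ne0\}.
\end{equation}

\subsection{Factorization}
Put $P_0=1$ and
$$
y_{i,r}=\frac{Q_i(w_{i,r})}{P_{i-1}(w_{i,r})},\qquad \eta_{i,r}=\frac{\mathrm dy_{i,r}}{y_{i,r}}.
$$
Over the locus of distinct ordered roots, $U^d$ is the product of the base with the torus whose coordinates are the $y_{i,r}$. If $\sum_r\lambda_{i,r}=e_i$ for all $i$, the monomial $y^\lambda$ has weight $\aa^eq^{\langle d,e\rangle}$.

For $d=d'+d''$ with $d',d''\neq0$, let $B\subset\A^{d'}\times\A^{d''}$ be the affine open set on which no root of the first collection equals a root of the second. The maps $B\to\A^d$ are \'etale, and together they cover the complement of the diagonal. A subscript $B$ denotes base change to $B$.

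\begin{Lemma}\label{fact}
There is an $\bA$-equivariant isomorphism $Z^d_B\cong(Z^{d'}\times Z^{d''})_B$ which identifies $U^d_B$ with $(U^{d'}\times U^{d''})_B$ and preserves all $w_{i,r}$ and $y_{i,r}$.
\end{Lemma}
\begin{proof}
By Theorem 1.6(3) of \cite{BDF}, the usual factorization isomorphism has these properties with the residues of $Q_i/P_i$ in place of the $y_{i,r}$. We correct it on each factor by the substitution $y_{i,r}\mapsto f_i(w_{i,r})y_{i,r}$, where $f_i$ is the ratio $P_i/P_{i-1}$ for the other factor. This substitution is an automorphism in the two cases above: it is $Q_i\mapsto f_iQ_i\bmod P_i$ in the first, and it multiplies $Q_i,Q_{i+1},F$ by units in the second. By the usual factorization, it and its inverse are regular outside codimension two. They extend because the variety is normal and affine. They preserve the boundary divisor because they do so at its generic points.
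\end{proof}

\subsection{Laumon spaces}
The Laumon space $\cQ^d$ parametrizes flags of subsheaves $W_1\subset\dots\subset W_{n-1}\subset W_n=\cO_{\PP^1}^n$, with $W_i$ of rank $i$ and degree $-d_i$, whose fiber at $\infty$ is the standard flag. It is smooth of dimension $2|d|$, and it has a proper map to $Z^d$ which is an isomorphism over $U^d$, see \cite{Ku}. Let $L^d\subset\cQ^d$ be the preimage of the $\bA$-fixed locus of $Z^d$.

For a collection $\kappa=(\kappa_\gamma)$ of nonnegative integers indexed by the positive roots, put
$$
\Conf_\kappa=\prod_\gamma\Sym^{\kappa_\gamma}\A^1,\qquad r(\kappa)=\sum_\gamma\kappa_\gamma(|\gamma|-1),\qquad C_\kappa=\Conf_\kappa\times\C^{r(\kappa)}.
$$
All our stratifications can be ordered so that unions of initial strata are open.

\begin{Lemma}\label{cells}
The variety $L^d$ is stratified by the affine spaces $C_\kappa$ with $\sum\kappa_\gamma\gamma=d$, each of dimension $|d|$. The variety $\cQ^d$ is equivariantly stratified by the products $U^{d'}\times C_\kappa$ with $d'+\sum\kappa_\gamma\gamma=d$, with a linear action on $\C^{r(\kappa)}$. The map from such a stratum to $Z^d$ factors through a finite map $Z^{d'}\times\Conf_\kappa\to Z^d$.
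\end{Lemma}
\begin{proof}
A point of $L^d$ is a flag of submodules $W_i\subset\C[t]^i$ of colength $d_i$. Starting from the top, write $W_i\subset W_{i+1}\cap\C[t]^i$ in Hermite normal form. Row $j$ of this triangular matrix has a monic diagonal entry, of degree $\kappa_{\epsilon_j+\dots+\epsilon_i}$, and $i-j$ arbitrary entries of smaller degree. This gives the cells $C_\kappa$, which are the repelling Bia\l ynicki-Birula cells of $\cQ^d$.

Next stratify $\cQ^d$ by the degree $d'$ of the saturation of the flag. The universal flag on the affine variety $U^{d'}\times\A^1$ splits equivariantly into line bundles, and the Pl\"ucker vectors trivialize them. So the stratum is $U^{d'}\times L^{d-d'}$. Its map to $Z^d$ multiplies the Pl\"ucker vectors by products of the diagonal entries.
\end{proof}

\section{The vertex function}\label{vertex}

Write $a_i=s_{i+1}/s_i$ and $z_i=x_{i+1}/x_i$, and let $\varphi(x)=\prod_{k\ge0}(1-q^kx)$.

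\begin{Definition}
The vertex function and its normalization are the power series
$$
V(\aa,\zz)=\sum_d\zz^d\sum_p(-1)^p(\hd)^{|d|-p}\,\chi(\cQ^d,\Omega^p),\qquad
\psi=V(\aa,\zz)\prod_{\gamma}\frac{\varphi(\hd\zz^\gamma)}{\varphi(q\zz^\gamma)}.
$$
\end{Definition}

By localization, $V$ is the vertex function of $X$ at the standard flag \cite{KZ,Di}, with each K\"ahler parameter multiplied by $\hd$. By \cite{BFS}, it is the series $p_n(x;s|q,\hbar)$ of \cite{NS}. Put
$$
\zeta(x)=\frac{(1-\hbar x)(1-\hd x)}{(1-x)(1-qx)}.
$$

\begin{Theorem}[\cite{NS}, Theorems 1.2--1.4]\label{NS}
The series $\psi$ equals $1$ at $\zz=0$. It is invariant under $\aa\leftrightarrow\zz$ and under $\hbar\leftrightarrow\hd$. It satisfies
$$
\sum_{i=1}^n s_i\prod_{j<i}\zeta(x_i/x_j)\cdot\psi|_{x_i\mapsto qx_i}=(s_1+\dots+s_n)\,\psi .
$$
\end{Theorem}

In particular $\psi=1$ at $\aa=0$, so $\psi=V(\aa,\zz)/V(0,\zz)$. The equation has only one solution equal to $1$ at $\zz=0$. Indeed, it expresses the coefficient of $\zz^d$, multiplied by a nonzero linear form in the $s_i$, through lower coefficients.

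\section{Forms on the space of maps}\label{forms}

\subsection{Du Bois complexes}
Let $Y$ be a variety with an $\bA\times\C^\times_q$-equivariant map to $Z^d$. Embed it equivariantly as an open subset of a variety $\overline Y$ which is proper over $Z^d$. Let $K^p(Y)$ be the derived global sections of the $p$-th Du Bois complex of the pair $(\overline Y,\overline Y\setminus Y)$, and put $K(Y)=\bigoplus_pK^p(Y)$. We use the following standard properties, see \cite{DB,GN} and chapter 7 of \cite{PS}. They hold for complexes of equivariant $\C[Z^d]$-modules, since resolutions can be chosen equivariantly.
\begin{itemize}
\item $K(Y)$ does not depend on $\overline Y$, and it is contravariant for maps of pairs. If $\overline Y$ is smooth with simple normal crossing boundary $D$, then $K^p(Y)=R\Gamma(\overline Y,\Omega^p(\log D)(-D))$.
\item A closed invariant subvariety $Y'\subset Y$ gives a triangle $K(Y\setminus Y')\to K(Y)\to K(Y')$.
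\item $K$ is compatible with products and with \'etale base change. A factor $\C^r$ with a linear action, mapping to a point, contributes $H^r(\PP^r,\Omega^r)$.
\end{itemize}

\begin{Definition}
Let $K_{d,e}$ be the part of $\bA$-weight $e$ in $K(U^d)$, and let
$$
N_{d,e}=\RHom_{R_d}(K_{d,e},\omega_d).
$$
\end{Definition}

The cohomology of $K_{d,e}$ consists of the groups (\ref{groups}). It is finitely generated over $R_d$, so $K_{d,e}$ is a perfect complex. Lemma \ref{fact} gives
\begin{equation}\label{factK}
(K_{d,e})_B\cong\bigoplus_{e'+e''=e}(K_{d',e'}\otimes K_{d'',e''})_B,
\end{equation}
and likewise for $N_{d,e}$.

We assign to a $p$-form of weight $\aa^eq^m$ the \emph{bidegree}
\begin{equation}\label{bideg}
\big(m-\langle d,e\rangle,\ m-\langle d,e\rangle-p\big).
\end{equation}
Thus $y^\lambda$, $w$, $\mathrm dw$ and $\eta$ have bidegrees $(0,0)$, $(1,1)$, $(1,0)$ and $(0,-1)$. This rule grades $K_{d,e}$, $\omega_d$ and $N_{d,e}$. In the character of a bigraded complex, a class of bidegree $(b_1,b_2)$ and cohomological degree $j$ counts as $(-1)^{j}(-\hbar)^{b_1}(-\hd)^{b_2}$. A bar denotes the inversion of $\hbar$ and $\hd$ in a rational function.

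\subsection{Euler characteristic and duality}

\begin{Proposition}\label{euler}
Formula (\ref{alt}) holds, and $\Char N_{d,e}=\overline{q^{-\langle d,e\rangle}\psi_{d,e}}$.
\end{Proposition}
\begin{proof}
By Lemma \ref{cells}, $R\Gamma(\cQ^d,\Omega^\bullet)_e$ is an iterated extension of the complexes
\begin{equation}\label{pieces}
K_{d',e}\otimes\Omega^{\bullet-r(\kappa)}(\Conf_\kappa)[-r(\kappa)],\qquad d'+\textstyle\sum\kappa_\gamma\gamma=d.
\end{equation}
So $V$ is the generating series of the right side of (\ref{alt}) multiplied by
$$
\prod_\gamma\sum_{k\ge0}(\hd\zz^\gamma)^k\prod_{l=1}^k\frac{1-q^l/\hd}{1-q^l}=\prod_\gamma\frac{\varphi(q\zz^\gamma)}{\varphi(\hd\zz^\gamma)}.
$$
This proves (\ref{alt}), which says that $\Char K_{d,e}=(\hd)^{-|d|}q^{-\langle d,e\rangle}\psi_{d,e}$. For every perfect bigraded complex $C$ we have $\Char\RHom(C,\omega_d)=(\hd)^{-|d|}\,\overline{\Char C}$, as one checks on free modules.
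\end{proof}

\begin{Proposition}\label{conc}
The complex $N_{d,e}$ has cohomology only in degree $0$. So does $\widehat N_{d,e}=\RHom_{R_d}(R\Gamma(\cQ^d,\Omega^\bullet)_e,\omega_d)$, and the natural map $\widehat N_{d,e}\to N_{d,e}$ is surjective.
\end{Proposition}
\begin{proof}
For an equivariant vector bundle $\mathcal F$ on $\cQ^d$ we have
$$
\RHom_{R_d}\big(R\Gamma(\cQ^d,\mathcal F)_e,\omega_d\big)\cong R\Gamma_{L^d}\big(\cQ^d,\mathcal F^\vee\otimes\omega_{\cQ^d}\big)_{-e}\,[\,|d|\,].
$$
To see this, embed $Z^d$ in $\A^d\times\C^b$ by functions of positive weights. Grothendieck duality for the proper map $\cQ^d\to\A^d\times\C^b$ reduces the formula to graded local duality along $\A^d\times0$, which is clear for free modules. The variety $L^d$ is stratified by smooth affine varieties of codimension $|d|$ in $\cQ^d$. Hence the local cohomology lies in degree $|d|$, and $\widehat N_{d,e}$ lies in degree $0$.

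Next, $K_{d,0}=0$ for $d\neq0$. Indeed, the action of the subgroup $a_1=\dots=a_{n-1}=a$ extends to a map $\A^1\times Z^d\to Z^d$. This map preserves the boundary and sends $0\times Z^d$ into it. The pullback of an invariant class is independent of $a$ and vanishes at $a=0$, so the class is zero.

Now let $e\neq0$ and use induction on $|d|$. There is a triangle $J\to\widehat N_{d,e}\to N_{d,e}$, in which $J$ is an iterated extension of the duals of (\ref{pieces}) with $\kappa\neq0$. Only terms with $d'\ne0$ occur, since $e\neq0$. The finite map $\A^{d'}\times\Conf_\kappa\to\A^d$ has codimension $r(\kappa)$. By duality for this map, the dual of (\ref{pieces}) is $N_{d',e}\otimes\Omega^\bullet(\Conf_\kappa)$ up to regrading, and it lies in degree $0$. So $J$ is a module, and it remains to show that its submodule $H^{-1}(N_{d,e})$ vanishes.

By (\ref{factK}) and induction, $H^{-1}(N_{d,e})$ is supported on the diagonal. The difference between the centers of mass on $\A^{d'}$ and on $\Conf_\kappa$ vanishes over the diagonal, and it is a nonzerodivisor on $N_{d',e}\otimes\Omega^\bullet(\Conf_\kappa)$. So $J$ has no nonzero submodule supported on the diagonal.
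\end{proof}

From now on we regard $N_{d,e}$ as a bigraded $R_d$-module.

\section{Chains on an elliptic curve}\label{chains}

\subsection{Strata}
Fix an elliptic curve $E$ with origin $o$. For $c\le0$, let $\cM^c_{d,e}$ be the stack of chains $V_1\to\dots\to V_{n-1}$ of vector bundles on $E$, where $V_i$ has rank $d_i$, degree $e_i$, and all Harder--Narasimhan slopes greater than $c$. The arrows are arbitrary maps of sheaves. This stack is of finite type. Let
$$
M^c_{d,e}=H^{BM}_*(\cM^c_{d,e},\C)
$$
be the graded dual of its compactly supported cohomology. We omit $c$ when $c=0$. The ring $R_d$ acts on $M^c_{d,e}$, with $w_{i,r}$ standing for the Chern roots of $V_i|_o$.

For coprime $k>0$ and $l$, the stack of stable bundles of rank $k$ and degree $l$ is $E\times B\C^\times$, where the map to $E$ is the determinant \cite{At}. Its cohomology is $H^*(E)[w]$, where $w=c_1(V|_o)/k$ and $c(V|_o)=(1+w)^k$. A derived equivalence of $E$ identifies semistable bundles of slope $l/k$ with torsion sheaves \cite{Mu,BS}. Laumon's computation for torsion sheaves, see \cite{He}, then shows that pullback along the direct sum map gives
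\begin{equation}\label{sym}
H^*(\Bun^{ss}_{\nu k,\nu l})\cong\Sym^\nu\big(H^*(E)[w]\big).
\end{equation}

\begin{Lemma}\label{strata}
The stack $\cM^c_{d,e}$ has a stratification indexed by the unordered decompositions
\begin{equation}\label{dec}
(d,e)=\sum_{h=1}^\nu(k_h\gamma_h,\,l_h\gamma_h),
\end{equation}
where $\gamma_h$ is a positive root, $k_h>0$ and $l_h$ are coprime, and $l_h/k_h>c$. The homology of each stratum is pure. It is a direct summand of $H^*(E^\nu)[w_1,\dots,w_\nu]$, on which $R_d$ acts by $P_i=\prod_h(t-w_h)^{k_h\gamma_{h,i}}$.
\end{Lemma}
\begin{proof}
The arrows preserve the Harder--Narasimhan filtrations. So each chain has a canonical filtration whose quotients are chains of semistable bundles of a single slope. Suppose that all slopes of a chain $V'$ of type $(d',e')$ exceed those of a chain $V''$ of type $(d'',e'')$. Then $\Ext^1(V''_i,V'_j)=0$. The extensions of $V''$ by $V'$ therefore form the vector bundle stack $[\bigoplus\Hom(V''_i,V'_{i+1})/\bigoplus\Hom(V''_i,V'_i)]$, of rank
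\begin{equation}\label{rank}
\langle e'',d'\rangle-\langle d'',e'\rangle .
\end{equation}

Consider chains of a single slope. A map between semistable bundles of equal slope has constant rank on $E$, and its kernel and cokernel are semistable of that slope. Stratify by the ranks of all compositions $V_i\to V_j$. On a stratum, all fibers of the chain are isomorphic to one quiver representation $\bigoplus_\gamma I_\gamma^{\oplus\nu_\gamma}$, where $I_\gamma$ is the indecomposable of dimension $\gamma$. The chain is then a torsor under the automorphism group of this representation. The induced $\prod GL_{\nu_\gamma}$-torsor is a collection of semistable bundles $W_\gamma$ of the given slope. The unipotent radical is filtered by bundles $W_\gamma^\vee\otimes W_{\gamma'}$ of degree zero. So the stratum is an iterated torsor under vector bundle stacks of rank zero over a product of stacks of semistable bundles. Now apply (\ref{sym}).
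\end{proof}

By purity, the long exact sequences of this stratification break into short ones. So $M^c_{d,e}$ is finitely generated over $R_d$, it is filtered by the homology of the strata, and the restriction $\res:M^c_{d,e}\to M_{d,e}$ is surjective. We give $M^c_{d,e}$ its Hodge bigrading, in which the fundamental class of a smooth stack of dimension zero has bidegree $(0,0)$.

\subsection{Characters}
Let $[\cM]$ be the character of $H^*_c(\cM)$, in which a class of Hodge type $(b_1,b_2)$ counts as $(-\hbar)^{b_1}(-\hd)^{b_2}$. The recursion (\ref{rec}) in the next proof is closely related to the eigenvalue equation for the operator $\mathcal T$ in Proposition 4.2 of \cite{LNS}.

\begin{Proposition}\label{count}
We have $\psi_{d,e}=q^{\langle d,e\rangle}[\cM_{d,e}]$. Consequently $M_{d,e}$ and $N_{d,e}$ have the same finite dimension in every bidegree.
\end{Proposition}
\begin{proof}
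For this proof, impose $s_ix_i=qx_is_i$ and let all other pairs of variables commute. Then $\aa^e\zz^d=q^{(d,e)}\zz^d\aa^e$. We allow power series in $\zz,\aa$, and put
$$
\Psi(x,s)=\sum\psi_{d,e}\zz^d\aa^e,\qquad \Psi_E(x,s)=\sum q^{\langle d,e\rangle}[\cM_{d,e}]\zz^d\aa^e .
$$
By (\ref{sym}), $g(x)=\sum_\nu[\Bun^{ss}_{\nu k,\nu l}]x^\nu$ is the plethystic exponential of $x(1-\hbar)(1-\hd)/(q-1)$. Hence $g(qx)=\zeta(x)g(x)$. The sum of (\ref{rank}) and $\langle d,e\rangle-\langle d',e'\rangle-\langle d'',e''\rangle$ is $(d',e'')$. So the proof of Lemma \ref{strata} gives
$$
\Psi_E=\prod_{l/k>0}\ \prod_\gamma g\big(q^{kl}\zz^{k\gamma}\aa^{l\gamma}\big),
$$
with slopes increasing from left to right.

Let $v_i=x_is_i$. The pairs $(x,v)$ and $(v,s)$ satisfy the same relations as $(x,s)$. Substituting them for $(x,s)$ changes the index $(d,e)$ of the monomial $q^{(d,e)/2}\zz^d\aa^e$ into $(d+e,e)$ and $(d,d+e)$ respectively. Separating the slopes below, at, and above $1$, we find
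\begin{equation}\label{rec}
\Psi_E(x,s)=\Psi_E(x,v)\,G\,\Psi_E(v,s),\qquad G=\prod_{i<j}g(v_j/v_i).
\end{equation}
Both substitutions raise the total degree of a monomial with $d,e\neq0$. So (\ref{rec}) has only one solution equal to $1$ plus a series in such monomials. It suffices to show that $\Psi$ solves (\ref{rec}).

Put $\mathsf D(x,s)=\sum_i\prod_{j<i}\zeta(x_i/x_j)\,s_i$. We have
\begin{equation}\label{two}
\mathsf D(x,s)\,\Psi=\Psi\sum_is_i,\qquad
\Big(\sum_ix_i^{-1}\Big)\Psi=\Psi\sum_ix_i^{-1}\prod_{j>i}\zeta(s_j/s_i).
\end{equation}
The first equation is the one in Theorem \ref{NS}. To get the second, apply the antiautomorphism $x_i\leftrightarrow s_i$ and then the automorphism $x_i\mapsto x_{n+1-i}^{-1}$, $s_i\mapsto s_{n+1-i}^{-1}$. They fix $\Psi$ by Theorem \ref{NS} and by (\ref{alt}) and (\ref{flip}).

Write (\ref{two}) for the pair $(x,v)$ and take the commutator of the two equations. Since $[x_i^{-1},v_j]=\delta_{ij}(1-q^{-1})s_i$, we obtain
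$$
\mathsf D(x,s)\,\Psi(x,v)=\Psi(x,v)\,\mathsf D',\qquad \mathsf D'=\sum_is_i\prod_{j>i}\zeta(v_j/v_i).
$$
The identity $g(qx)=\zeta(x)g(x)$ gives $\mathsf D'G=G\,\mathsf D(v,s)$. Finally, $\mathsf D(v,s)\Psi(v,s)=\Psi(v,s)\sum s_i$. Thus $\Psi(x,v)G\Psi(v,s)$ solves the first equation of (\ref{two}). It equals $1$ at $\zz=0$, so it equals $\Psi$.

For the last assertion, $\Char M_{d,e}=\overline{[\cM_{d,e}]}=\Char N_{d,e}$ by Proposition \ref{euler}. Neither character involves cancellation, by purity and Proposition \ref{conc}.
\end{proof}

\subsection{Classes supported on the diagonal}

\begin{Lemma}\label{torsion}
Suppose that $|d|\ge2$ and that $(d,e)$ is not of the form $(k\epsilon_i,\epsilon_i)$. Then no nonzero element of $M_{d,e}$ is supported on the diagonal.
\end{Lemma}
\begin{proof}
The homology of a stratum with $\nu\ge2$ in (\ref{dec}) has no such element. A stratum $S$ with $\nu=1$ exists only if $(d,e)=(k\gamma,l\gamma)$ with $k,l$ coprime and positive, and it is then unique and open. So it suffices to show that an element $\xi$ supported on the diagonal restricts to zero on $S$.

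Suppose that $\gamma$ is not simple. Consider the open substack on which all nonzero $V_i$ are stable and all arrows between them, except possibly the first, are isomorphisms. It contains $S$. It is the quotient by $(\C^\times)^2$ of the union of $E\times E$ and $E\times\C$, glued along the diagonal and $E\times0$. This union has pure compactly supported cohomology, as do its pieces $E\times\C$ and $E\times(E\setminus o)$. Its equivariant homology is therefore free over $H^*(B(\C^\times)^2)=\C[w,w']$. The ideal of the diagonal contains an element acting as $w-w'$ plus a nilpotent class. So $\xi$ vanishes on this substack.

Suppose that $\gamma$ is simple. Then the stack is smooth and $k,l\ge2$. Write $(k,l)=(k',l')+(k'',l'')$ with positive entries and $k''l'-k'l''=1$, and let $S'$ be the corresponding stratum. No lattice polygon lies strictly between the Harder--Narasimhan polygons of $S$ and $S'$, so $S\cup S'$ is open. We have $H^*(S')=H^*(E^2)[w',w'']$, and hence $\xi|_{S'}=0$. The stratum $S'$ is a divisor, and its normal bundle has first Chern class $c_1\in w''-w'+H^2(E^2)$.

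The classes of $\det^*H^*(E)[w]$, with $w=c_1(V|_o)/k$, are defined on the whole stack. They map isomorphically to $H^*(S)$ and injectively to $H^*(S')/(c_1)\cong H^*(E^2)[w]$. On $S\cup S'$, write $\xi$ as the sum of such a class $\xi_0$ and a class pushed forward from $S'$. Restricting to $S'$ shows that $\xi_0|_{S'}$ is divisible by $c_1$. So $\xi_0=0$, and $\xi|_S=0$.
\end{proof}

\subsection{Localization}
Choose $\ell$ so large that $H^0(E,\End(V_i)(-\ell o))=0$ on $\cM^c_{d,e}$. Chains together with trivializations of the $V_i$ on the divisor $\ell o$ form an algebraic space $Y_{d,e}$ of finite type. Up to a shift, $M^c_{d,e}$ is its equivariant Borel--Moore homology for $G_d=\prod GL_{d_i}$. Let $T\subset G_d$ be the diagonal torus.

\begin{Lemma}\label{loc}
Pushforward along the direct sum maps gives an isomorphism
$$
\bigoplus_{e'+e''=e}(M^c_{d',e'}\otimes M^c_{d'',e''})_B\cong(M^c_{d,e})_B .
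$$
\end{Lemma}
\begin{proof}
The $G_{d'}\times G_{d''}$-equivariant homology of $Y_{d,e}$ is $M^c_{d,e}\otimes_{R_d}(R_{d'}\otimes R_{d''})$. The scalars in $G_{d'}$ have fixed locus $\bigsqcup Y_{d',e'}\times Y_{d'',e''}$. A subtorus $T'\subset T$ fixing a point of $Y_{d,e}$ acts on the corresponding chain and splits it into weight spaces. If $\mathrm{Lie}(T')$ has a point over $B$, this splitting refines the one given by $d=d'+d''$, so the point lies in the fixed locus. The homology of the complement of the fixed locus is supported on the Lie algebras of its stabilizers. It therefore vanishes over $B$.
\end{proof}

The components $Y_\lambda$ of $Y_{d,e}^T$ consist of sums of line bundles $\cL_{i,r}$ of degrees $\lambda_{i,r}>c$, with zero arrows. Each is a bundle of affine spaces over $E^{|d|}$. Put $\Delta=\prod_i\prod_{r\ne r'}(w_{i,r}-w_{i,r'})$. By localization, every $\xi\in M^c_{d,e}$ can be written uniquely as
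\begin{equation}\label{coeff}
\xi=\Delta^{-\ell}\sum_\lambda\xi_\lambda\cap[Y_\lambda],\qquad\xi_\lambda\in H^*(E^{|d|})\otimes\C(w).
\end{equation}
The factor $\Delta^{-\ell}$ makes $\xi_\lambda$ independent of $\ell$ and gives it the same bidegree as $\xi$. If $\xi$ corresponds to $\xi'\otimes\xi''$ under Lemma \ref{loc}, then $\xi_{(\lambda',\lambda'')}$ is $\xi'_{\lambda'}\xi''_{\lambda''}$ times a fixed unit on $B$.

\section{Forms and chains}\label{theorems}

We now compare the modules $M_{d,e}$ and $N_{d,e}$ and deduce (\ref{main}).

\subsection{The pairing}
Choose $\alpha\in H^{1,0}$ and $\beta\in H^{0,1}$ on $\Pic^0(E)$ such that $\beta\alpha$ is the class of a point. We identify $\Pic^\lambda(E)$ with $\Pic^0(E)$ using $o$. The universal line bundle of degree $\lambda$ has
\begin{equation}\label{poincare}
c_1=w+\varpi+\lambda[o],\qquad\varpi^2=2\alpha\beta[o],
\end{equation}
where $\varpi\in H^1(\Pic^\lambda(E))\otimes H^1(E)$ is nondegenerate.

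Let $H^*(E^{|d|})$ act on the exterior algebra generated by the $\mathrm dw_{i,r}$ and $\eta_{i,r}$, as follows. The class $\alpha_{i,r}$ acts as multiplication by $\mathrm dw_{i,r}$, and $\beta_{i,r}$ as contraction with $y_{i,r}\partial/\partial y_{i,r}$. A form $\sigma\in\Omega^\bullet(U^d)_e$ is a finite sum $\sum y^\lambda\sigma_\lambda$, with $\sigma_\lambda$ in this exterior algebra over $\C(w)$. Let $\Omega^{>c}_{d,e}$ be the $R_d$-submodule of forms involving only those $\lambda$ with all $\lambda_{i,r}>c$.

\begin{Definition}
For $\xi\in M^c_{d,e}$ and $\sigma\in\Omega^{>c}_{d,e}$, let $\{\xi,\sigma\}$ be the part of degree $|d|$ of the form
$$
\sum_\lambda(\xi_\lambda\cdot\sigma_\lambda)\big|_{\eta=0}.
$$
\end{Definition}

This form is invariant under permutations of the roots of each $P_i$, so it is a rational section of $\omega_d$. The pairing is $R_d$-bilinear and preserves bidegrees. By Lemmas \ref{fact} and \ref{loc}, over $B$ it is the product of the pairings for $d'$ and $d''$, up to a unit and Koszul signs.

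We first compute it for $d=k\epsilon_i$, dropping the index $i$. Let $\Lambda$ be the free supercommutative algebra on even generators $p_j,L_j$ $(j\ge1)$ and odd generators $\mathrm dp_j$ $(j\ge1)$ and $\iota_j$ $(j\ge0)$. The vector fields $\sum_rw_r^jy_r\partial/\partial y_r$ are regular on $Z^d$, being given by $\dot Q=t^jQ\bmod P$. Let $\Lambda$ act on forms, with $\iota_j$ and $L_j$ acting as contraction and Lie derivative along these fields, and with $p_j=\sum w_r^j$ and $\mathrm dp_j$ acting by multiplication. These operators supercommute. Let $\mathsf s:\A^d\to U^d$ be the section $Q=1$.

\begin{Lemma}\label{onevertex}
Let $(d,e)=(k\epsilon_i,l\epsilon_i)$. There is a surjection of rings $\Lambda\to H^*(\cM^c_{d,e})=M^c_{d,e}$ such that, for $\xi\in\Lambda$, the form $\{\xi,\sigma\}$ is the part of degree $k$ of $(-1)^{(k-1)l}\,\mathsf s^*(\xi\cdot\sigma)$.
\end{Lemma}
\begin{proof}
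For a polynomial $f$, consider the sum of the values of $f$ on the Chern roots of the universal bundle on $\cM^c_{d,e}\times E$. By (\ref{poincare}), its restriction to $Y_\lambda\times E$ is
\begin{equation}\label{taut}
\sum_r\Big(f(w_r)+f'(w_r)\varpi_r+\big(\lambda_rf'(w_r)+f''(w_r)\alpha_r\beta_r\big)[o]\Big).
\end{equation}
For $f=t^{j+1}$, the four K\"unneth components act on $y^\lambda\sigma_\lambda$ as $p_{j+1}$, $\mathrm dp_{j+1}$, $(j+1)\iota_j$ and $(j+1)L_j$. We send these elements of $\Lambda$ to the corresponding K\"unneth components. This map is surjective by Atiyah and Bott \cite{AB}.

The space $Y_{d,e}$ is smooth, and the normal bundle of $Y_\lambda$ has class $-\sum_{r\neq r'}R\Gamma(\cL_r^{-1}\cL_{r'}(-\ell o))$. By Serre duality, the product of the Euler classes of $R\Gamma(\cL)$ and $R\Gamma(\cL^{-1})$ is $(-1)^{\deg\cL}$. So the normal bundle has Euler class $(-1)^{(k-1)l}\Delta^\ell$, and $\xi_\lambda=(-1)^{(k-1)l}\xi|_{Y_\lambda}$. Finally, summing over $\lambda$ and setting $\eta=0$ is the restriction to $y_1=\dots=y_k=1$.
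\end{proof}

\begin{Proposition}\label{regular}
The pairing takes values in $\omega_d$.
\end{Proposition}
\begin{proof}
We use induction on $|d|$. If $|d|\ge3$, then by factorization $\{\xi,\sigma\}$ is regular outside the diagonal, which has codimension at least two. Lemma \ref{onevertex} covers $d=\epsilon_i$ and $d=2\epsilon_i$. For two nonadjacent vertices, both $U^d$ and the stack are products. The remaining case is that of two adjacent vertices, which we label $1$ and $2$.

Put $l=e_2-e_1$, $\delta=w_2-w_1$ and $H=H^*(E^2)[w_1,w_2]$. Let $\theta=(\beta_2-\beta_1)(\alpha_2-\alpha_1)$ be the class of the diagonal of $E^2$. With $\ell=1$, the space $Y_{d,e}$ maps to $E^2$ with fibers $H^0(\cL_1^{-1}\cL_2)$, and there is only one $\lambda$.
\begin{itemize}
\item If $l<0$, then $Y_{d,e}=E^2$ and $\xi_\lambda\in H$.
\item If $l>0$, then $Y_{d,e}$ is a vector bundle with Chern character $\exp(\delta)(l-\theta)$, by (\ref{poincare}). Its Euler class is $\delta^l(1-\theta/\delta)$, so $\xi_\lambda\in H\delta^{-l}(1+\theta/\delta)$.
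\item If $l=0$, the homology is generated over $H$ by the classes of the two components $E^2$ and $E\times\C$. So $\xi_\lambda\in H+H\theta/\delta$.
\end{itemize}
It suffices to show that $\sigma_\lambda$ and $\delta^{-l}(1+\theta/\delta)\sigma_\lambda$ have polynomial coefficients.

By (\ref{conifold}), $U^d=\A^1\times\C^\times\times\A^2$, with coordinates $w_1$, $F=y_1y_2$, $\mathsf x=y_1$ and $\mathsf x'=\delta/y_1$. A monomial of weight $e$ contains $\mathsf x^u(\mathsf x')^{u'}$ with $u,u'\ge0$ and $u'-u=l$. So $\sigma_\lambda$ is a sum of polynomials in $w_1$, $\mathrm dw_1$ and $\eta_1+\eta_2$, multiplied by
$$
\delta^{u'}\,\eta_1^{\,b}\,(\mathrm d\delta/\delta-\eta_1)^{b'},\qquad b,b'\in\{0,1\},\quad b\le u,\quad b'\le u'.
$$
This has no pole. The operator $1+\theta/\delta$ is the algebra automorphism which sends $\eta_1$ to $\eta_1+\mathrm d\delta/\delta$ and fixes $\eta_1+\eta_2$, $\mathrm dw_1$ and $\mathrm dw_2$. So $\delta^{-l}(1+\theta/\delta)$ turns the displayed form into $\delta^{u}(\eta_1+\mathrm d\delta/\delta)^b(-\eta_1)^{b'}$, which has no pole either.
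\end{proof}

Since $U^d$ is affine, restriction gives a morphism $K_{d,e}\to\Omega^\bullet(U^d)_e=\bigcup_c\Omega^{>c}_{d,e}$. Since $K_{d,e}$ is perfect, this morphism lifts to $\Omega^{>c}_{d,e}$ for $c\ll0$, and any two lifts agree after decreasing $c$. For such $c$, the pairing defines a map of bigraded $R_d$-modules
$$
\Phi:M^c_{d,e}\longrightarrow\Hom_{R_d}(\Omega^{>c}_{d,e},\omega_d)\longrightarrow N_{d,e}.
$$
Over $B$, under (\ref{factK}) and Lemma \ref{loc}, it is the sum of the maps $\Phi'\otimes\Phi''$ for the two factors, up to a unit and Koszul signs.

\subsection{Bundles of degree one}
The case excluded from Lemma \ref{torsion} needs a separate argument.

\begin{Lemma}\label{degone}
Let $(d,e)=(k\epsilon_i,\epsilon_i)$ and $c\ll0$. Then $\Phi$ is surjective and $\ker\Phi=\ker(\res)$.
\end{Lemma}
\begin{proof}
Here $\cQ^d=Z^d=\A^{2k}$. Write $Q=\sum_{j<k}b_jt^j$. A form of weight one on $Z^d$ is $\sigma=\sum_j(b_j\sigma_j+\mathrm db_j\wedge\sigma'_j)$, with $\sigma_j,\sigma_j'\in\Omega^\bullet(\A^d)$. With $L_0=1$, we have $\mathsf s^*(L_j\sigma)=\sigma_j$ and $\mathsf s^*(\iota_j\sigma)=\sigma'_j$. The wedge product is a perfect pairing on $\Omega^\bullet(\A^d)$ with values in $\omega_d$. So by Lemma \ref{onevertex}, every element of $\widehat N_{d,e}$ has the form $\{\xi,\cdot\}$. By Proposition \ref{conc}, $\Phi$ is surjective.

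Let $I_M$ and $I_N$ be the kernels of the surjections from $\Lambda$ to $M_{d,e}$ and to $N_{d,e}$. We must show that they are equal. Our vector fields are tangent to the boundary of $Z^d$, so they lift to logarithmic vector fields on a functorial resolution, see section 4 of \cite{GKK}. Thus $\Lambda$ acts on $\Omega^\bullet(\log D)(-D)$, the map $\Phi$ is $\Lambda$-linear, and $I_N$ is the annihilator of $N_{d,e}$.

Let $\partial$ be the derivation of $\Lambda$ induced by the simultaneous translation of all $w_r$, with $p_0=k$ and $L_0=1$. It preserves $I_N$, because translations of $\A^1$ act on $(Z^d,U^d)$. It preserves $I_M$, because tensoring with a line defines an action of $B\C^\times$ on $\cM_{d,e}$ which translates the Chern roots. Put $w=p_1/k$ and $\Lambda_0=\ker\partial$. Since $\partial$ is locally nilpotent and $\partial w=1$, we have $\Lambda=\Lambda_0[w]$, and both ideals are extended from $\Lambda_0$.

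A bundle of degree one with positive slopes is stable, so $M_{d,e}=H^*(E)[w]$. By Proposition \ref{count}, the quotients of $\Lambda_0$ by both ideals have dimensions $1,2,1$ in total degrees $0,1,2$, and vanish in higher degrees. In degree $1$, $\Lambda_0$ has the basis $\mathrm dw,\iota_0$. In degree $2$, it has the basis $L_1-w,\ \mathrm dw\,\iota_0$. So each ideal is zero in degree $1$ and is determined by a line in degree $2$. We claim that both lines are spanned by
$$
\varrho=L_1-w-\mathrm dw\,\iota_0 .
$$

On the stack of stable bundles, $H^0(\End V)$ and $H^1(\End V)$ are trivial line bundles. By Riemann--Roch, $\int_E\ch_2(\End V)=0$. Since $\ch_2(\End V)=2k\ch_2(V)-c_1(V)^2$, this integral is $2kL_1-2p_1-2\,\mathrm dp_1\iota_0=2k\varrho$. Thus $\varrho\in I_M$.

The $R_d$-module $N_{d,e}$ is finite and free over $\C[w]$, hence Cohen--Macaulay. So its dual $K_{d,e}$ has a single cohomology group, whose annihilator is also $I_N$. The de Rham differential acts on this group. Therefore $I_N$ is stable under the odd derivation $[\mathrm d,\cdot\,]$, which sends $p_j$ to $\mathrm dp_j$ and $\iota_j$ to $L_j$. This derivation sends both $L_1-w$ and $\mathrm dw\,\iota_0$ to $-\mathrm dw$. As $\mathrm dw\notin I_N$, the line in $I_N$ is spanned by $\varrho$.
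\end{proof}

\subsection{The comparison theorem}

\begin{Theorem}\label{comparison}
For all $d$ and $e$, the map $\Phi$ induces an isomorphism of bigraded $R_d$-modules $H^{BM}_*(\cM_{d,e})\cong N_{d,e}$. Hence, with the bigrading (\ref{bideg}) on the left,
$$
\bigoplus_{p,m}H^{j,p}(d,e,m)\cong\Ext^j_{R_d}\big(H^{BM}_*(\cM_{d,e}),\omega_d\big).
$$
\end{Theorem}
\begin{proof}
We show by induction on $|d|$ that, for $c\ll0$, the map $\Phi$ is surjective with the same kernel as $\res:M^c_{d,e}\to M_{d,e}$. This is trivial for $d=0$. For $d=\epsilon_i$, both targets vanish unless $e=l\epsilon_i$ with $l>0$. In that case $M_{d,e}=H^*(E)[w]$, the module $K_{d,e}$ is free over $\C[w]$ on $y^l,\ y^l\mathrm dw,\ y^l\eta,\ y^l\mathrm dw\wedge\eta$, and the pairing is perfect.

Let $|d|\ge2$. By Lemma \ref{degone}, we may assume that Lemma \ref{torsion} applies. Over each $B$, both $\Phi$ and $\res$ are sums of tensor products of the corresponding maps for smaller $d$. By induction, their kernels agree over $B$. So the submodule $\res(\ker\Phi)\subset M_{d,e}$ is supported on the diagonal, and it vanishes by Lemma \ref{torsion}. We obtain bigraded maps
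$$
N_{d,e}\ \supset\ \mathrm{im}\,\Phi\ \twoheadrightarrow\ M_{d,e}.
$$
By Proposition \ref{count}, both are isomorphisms. The second statement follows because $K_{d,e}\cong\RHom_{R_d}(N_{d,e},\omega_d)$.
\end{proof}

\begin{Corollary}
The complex $K_{d,e}$ is zero unless $e\ge0$ and $e$ has the same support as $d$. In that case, the least $j$ for which some $H^{j,p}(d,e,m)$ is nonzero is $\sum_i\max(d_i-e_i,0)$.
\end{Corollary}
\begin{proof}
The condition says that $\cM_{d,e}$ is nonempty. The least $j$ is the codimension of the support of $M_{d,e}$. By Lemma \ref{strata}, the dimension of this support is the largest $\nu$ in (\ref{dec}) for $c=0$, which is $\sum_i\min(d_i,e_i)$.
\end{proof}

\subsection{Mirror symmetry}

\begin{Theorem}\label{mirror}
For all $d,e\in\Z^{n-1}_{\ge0}$ and all $j,p,m$, the Fourier--Mukai transform on $E$ induces an isomorphism
$$
H^{j,p}(d,e,m)\cong H^{\,j-|d|+|e|,\;|d|+|e|-p}\big(e,\,d,\,m+|d|-p\big).
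$$
\end{Theorem}
\begin{proof}
If a bundle $V$ has positive slopes, then $H^1(V\otimes\cL)=0$ for all $\cL\in\Pic^0(E)$. So its Fourier--Mukai transform is a vector bundle, whose formation commutes with base change. Let $V^\dagger$ be the dual of this bundle. The functor $V\mapsto V^\dagger$ exchanges rank and degree, and it sends semistable bundles of slope $\mu$ to semistable bundles of slope $1/\mu$. It is an antiequivalence of the category of bundles with positive slopes \cite{Mu}. It reverses the arrows of a chain, and so gives an isomorphism of stacks
$$
\cM_{d,e}\cong\cM_{e^*,d^*}.
$$

Let $M$ be the homology of this stack. It has commuting actions of $R_d$ and $R_{e^*}$, and it is finitely generated over each. The image of $R_d\otimes R_{e^*}$ in $\End(M)$ is thus finite over each of the two rings. Their ideals of elements of positive degree generate ideals with the same radical in this image. So the local cohomology $H^*_{\mathfrak m}(M)$ at the origin is the same for $R_d$ and for $R_{e^*}$.

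Put $k=m-\langle d,e\rangle$. The socle of $H^{|d|}_{\mathfrak m}(\omega_d)$ has bidegree $(0,-|d|)$. By Theorem \ref{comparison} and graded local duality,
$$
H^{j,p}(d,e,m)^\vee\cong H^{|d|-j}_{\mathfrak m}(M)_{(-k,\ p-k-|d|)}.
$$
The proof of Theorem \ref{comparison} does not depend on which Hodge index is written first. We apply it to $(e^*,d^*)$ with the opposite order, that is, with $\alpha\in H^{0,1}$ and $\beta\in H^{1,0}$. With $k'=m'-\langle e^*,d^*\rangle=m'-\langle d,e\rangle$, this gives
$$
H^{j',p'}(e^*,d^*,m')^\vee\cong H^{|e|-j'}_{\mathfrak m}(M)_{(p'-k'-|e|,\ -k')}.
$$
The right sides coincide when $j'=j-|d|+|e|$, $p'=|d|+|e|-p$ and $m'=m+|d|-p$. We conclude by (\ref{flip}).
\end{proof}

Using the same order of the Hodge indices on both sides instead, we lift the symmetry $\aa\leftrightarrow\zz$ of Theorem \ref{NS} at fixed $\hbar$.

\begin{Corollary}
$H^{j,p}(d,e,m)\cong H^{\,j-|d|+|e|,\;p-|d|+|e|}(e,d,m)$.
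\end{Corollary}

\section{Example: \texorpdfstring{$T^*\PP^1$}{T*P1}}\label{example}

Let $n=2$. We compute both sides of Theorem \ref{mirror} for $(d,e)=(2,1)$ without using the elliptic curve.

\subsection{Degree one}
We have $Z^1=\A^2$, with coordinates $w,y$ and boundary $y=0$. The complex $K_{1,2}$ lies in degree $j=0$. It is free over $\C[w]$ on
\begin{equation}\label{ex1}
y^2\,\mathrm dw\wedge\eta,\qquad y^2\eta,\qquad y^2\,\mathrm dw,\qquad y^2,
\end{equation}
for which $(p,m)$ equals $(2,3)$, $(1,2)$, $(1,3)$ and $(0,2)$.

\subsection{Degree two}
We have $Z^2=\A^4$. Its boundary is parametrized by $P=(t-w)^2-\delta^2$ and $Q=y(t-w+\delta)$. By (\ref{pieces}), $K_{2,1}$ is the complex
$$
\Omega^\bullet(Z^2)_1\longrightarrow\Omega^\bullet(\A^2_{w,\delta})\otimes\mathrm{Span}(y,\mathrm dy)
$$
in degrees $0$ and $1$. Both terms contain the factor $\Omega^\bullet(\A^1_w)$. After removing it, the first term is free over $\C[\delta^2]$, with a basis that maps to
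$$
y,\quad\delta y;\qquad\mathrm dy,\quad y\delta\,\mathrm d\delta,\quad y\delta^2\mathrm d\delta,\quad\delta\,\mathrm dy+y\,\mathrm d\delta;\qquad\delta\,\mathrm d\delta\wedge\mathrm dy,\quad\delta^2\mathrm d\delta\wedge\mathrm dy .
$$
The map is injective, so the cohomology lies in degree $j=1$. It is free over $\C[w]$ on
\begin{equation}\label{ex2}
y\,\mathrm d\delta,\qquad\mathrm d\delta\wedge\mathrm dy,\qquad y\,\mathrm dw\wedge\mathrm d\delta,\qquad\mathrm dw\wedge\mathrm d\delta\wedge\mathrm dy,
\end{equation}
for which $(p,m)$ equals $(1,2)$, $(2,2)$, $(2,3)$ and $(3,3)$.

\subsection{Comparison}
Theorem \ref{mirror} sends $(j,p,m)$ to $(j-1,\,3-p,\,m+2-p)$. This matches (\ref{ex2}) with (\ref{ex1}) in the order written. So first cohomology classes for $X$ correspond to global forms for $X^{!}$.

On the elliptic curve, $\cM_{1,2}$ is the stack of line bundles of degree two, and $\cM_{2,1}$ is the stack of stable bundles of rank two and degree one. Both are $E\times B\C^\times$. The four classes in each list correspond to a basis of $H^*(E)$, and
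$$
\psi_{1,2}=\psi_{2,1}=q^2\,\frac{(1-\hbar)(1-\hd)}{q-1}.
$$

\begin{thebibliography}{99}
\bibitem{AO} M. Aganagic and A. Okounkov, \emph{Elliptic stable envelopes}, J. Amer. Math. Soc. 34 (2021).
\bibitem{At} M. Atiyah, \emph{Vector bundles over an elliptic curve}, Proc. London Math. Soc. 7 (1957).
\bibitem{AB} M. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A 308 (1983).
\bibitem{BD} T. M. Botta and H. Dinkins, \emph{Vertex functions for bow varieties and their mirror symmetry}, arXiv:2507.13219.
\bibitem{BDF} A. Braverman, G. Dobrovolska and M. Finkelberg, \emph{Gaiotto--Witten superpotential and Whittaker D-modules on monopoles}, arXiv:1406.6671.
\bibitem{BF} A. Braverman and M. Finkelberg, \emph{Semi-infinite Schubert varieties and quantum $K$-theory of flag manifolds}, J. Amer. Math. Soc. 27 (2014).
\bibitem{BFGM} A. Braverman, M. Finkelberg, D. Gaitsgory and I. Mirkovi\'c, \emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math. 8 (2002).
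\bibitem{BFN} A. Braverman, M. Finkelberg and H. Nakajima, \emph{Coulomb branches of 3d $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. 23 (2019).
\bibitem{BFS} A. Braverman, M. Finkelberg and J. Shiraishi, \emph{Macdonald polynomials, Laumon spaces and perverse coherent sheaves}, arXiv:1206.3131.
\bibitem{BuF} M. Bullimore and A. Ferrari, \emph{Twisted Hilbert spaces of 3d supersymmetric gauge theories}, arXiv:1802.10120.
\bibitem{BFK} M. Bullimore, A. Ferrari and H. Kim, \emph{Supersymmetric ground states of 3d $\mathcal N=4$ gauge theories on a Riemann surface}, arXiv:2105.08783.
\bibitem{BS} I. Burban and O. Schiffmann, \emph{On the Hall algebra of an elliptic curve, I}, arXiv:math/0505148.
\bibitem{Di} H. Dinkins, \emph{3d mirror symmetry of the cotangent bundle of the full flag variety}, arXiv:2011.08603.
\bibitem{DS} H. Dinkins and A. Smirnov, \emph{Euler characteristic of stable envelopes}, arXiv preprint (2021).
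\bibitem{DB} Ph. Du Bois, \emph{Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere}, Bull. Soc. Math. France 109 (1981).
\bibitem{GW} D. Gaiotto and E. Witten, \emph{$S$-duality of boundary conditions in $\mathcal N=4$ super Yang--Mills theory}, Adv. Theor. Math. Phys. 13 (2009).
\bibitem{GHPT} O. Garc\'ia-Prada, D. Hern\'andez Ruip\'erez, F. Pioli and C. Tejero Prieto, \emph{Fourier--Mukai and Nahm transforms for holomorphic triples on elliptic curves}, arXiv:math/0406176.
\bibitem{GKK} D. Greb, S. Kebekus and S. Kov\'acs, \emph{Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties}, Compos. Math. 146 (2010).
\bibitem{GN} F. Guill\'en and V. Navarro Aznar, \emph{Un crit\`ere d'extension des foncteurs d\'efinis sur les sch\'emas lisses}, Publ. Math. IH\'ES 95 (2002).
\bibitem{He} J. Heinloth, \emph{Cohomology of the moduli stack of coherent sheaves on a curve}, in Geometry and Arithmetic, EMS (2012).
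\bibitem{KZ} P. Koroteev and A. Zeitlin, \emph{qKZ/tRS duality via quantum $K$-theoretic counts}, Math. Res. Lett. 28 (2021).
\bibitem{Ku} A. Kuznetsov, \emph{Laumon's resolution of Drinfeld's compactification is small}, Math. Res. Lett. 4 (1997).
\bibitem{LNS} E. Langmann, M. Noumi and J. Shiraishi, \emph{Basic properties of non-stationary Ruijsenaars functions}, arXiv:2006.07171.
\bibitem{Mu} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).
\bibitem{Na} H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, I}, arXiv:1503.03676.
\bibitem{NS} M. Noumi and J. Shiraishi, \emph{A direct approach to the bispectral problem for the Ruijsenaars--Macdonald $q$-difference operators}, arXiv:1206.5364.
\bibitem{Ok} A. Okounkov, \emph{Lectures on $K$-theoretic computations in enumerative geometry}, arXiv:1512.07363.
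\bibitem{PS} C. Peters and J. Steenbrink, \emph{Mixed Hodge Structures}, Springer (2008).
\bibitem{SS} G. Segal and A. Selby, \emph{The cohomology of the space of magnetic monopoles}, Comm. Math. Phys. 177 (1996).
\end{thebibliography}

\end{document}
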